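\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alt}{Alt}

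\title[Classification of $W$-algebras]{Classification of $W$-algebras with a simple classical limit\\ and their supersymmetric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every simple, finitely generated Poisson vertex superalgebra of strong CFT type is, up to free fields of weight $\frac12$, the Drinfeld--Sokolov reduction of a quadratic Lie superalgebra, and that all its quantizations are quantum Drinfeld--Sokolov reductions. More generally, so is every graded deformation of a finitely generated, nondegenerate generalized free field algebra. It follows that $N$-extended superconformal symmetry in these classical $W$-algebras always comes from $\osp(N|2)$. We also obtain $N=4$ classical $W$-algebras associated with $\psl(2n|2n)$.
\end{abstract}

\maketitle

\section{Introduction}

$W$-algebras entered conformal field theory as nonlinear extensions of the Virasoro algebra. The first examples were found by fixing a list of generating fields and solving the Jacobi identities, see \cite{BS} for the history. A systematic source of solutions is Drinfeld--Sokolov reduction \cite{FF,KRW,KW}, which attaches a classical and a quantum $W$-algebra to a Lie superalgebra $\g$ with an invariant form and an $\sll_2$-embedding. The classification problem asks whether the Jacobi identities have any other solutions of the same kind.

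Bowcock and Watts \cite{BW} took the first step. To a $W$-algebra with a good classical limit they attached a finite dimensional Lie superalgebra with an $\sll_2$-embedding, called its vacuum preserving algebra or wedge algebra. The wedge algebra of a Drinfeld--Sokolov reduction of $\g$ is $\g$ itself \cite{BW,FOT}. This determines the possible conformal weights of the generators. It leaves open whether the wedge algebra determines the $W$-algebra, and hence whether every such $W$-algebra is a reduction. Classifications have been obtained for special lists of generators. Examples are the extensions of the Virasoro algebra by fields of weights $1$ and $\frac32$ \cite{FL,DS} and, under a hypothesis of generation in low weights, the type $(2,3,4,\dots)$ \cite{Lin} and its $N=2$ analogue \cite{CKLSS}. First order deformations of freely generated vertex algebras are studied in \cite{KQ}. To our knowledge, no classification was known for an arbitrary list of generators.

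The same question underlies the theory of supersymmetric (SUSY) $W$-algebras. Ragoucy, Sevrin and Sorba \cite{RSS96} related $N=2$ $W$-algebras obtained by reduction to $\sll(2|1)$-embeddings. Ragoucy, Song and Suh \cite{RSS23} constructed the $N=2$ structure of the classical principal $W$-algebra of $\sll(n+1|n)$, and conjectured that $W$-algebras with $N$ supersymmetries are related to $\osp(N|2)$-embeddings.

In this paper we solve the classification problem for $W$-algebras with a simple classical limit. No list of generators is fixed, and no Lie superalgebra is assumed to be given. The main results are the following.
\begin{itemize}
\item Simple Poisson vertex algebras (PVAs) of strong CFT type without fields of weight $\frac12$ are in bijection with quadratic Lie superalgebras $\g$ equipped with a homomorphism $\sll_2\to\g$, for which $\g$ is a sum of finite dimensional modules with finite multiplicities. The finitely generated ones are exactly the classical Drinfeld--Sokolov reductions (Theorem \ref{thm:classical} and Corollary \ref{cor:classical}).
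\item Every graded deformation of a nondegenerate generalized free field algebra with finitely many generators is a quantum Drinfeld--Sokolov reduction, up to fields of weight $\frac12$ (Theorem \ref{thm:quantum}). In particular, this holds for every quantization of a finitely generated PVA as above (Corollary \ref{cor:quantization}). This is a converse to the theorem of Creutzig and Linshaw \cite{CL} that $W$-algebras have free field limits.
\item If such a PVA is $N$-extended superconformal, then $\sll_2\to\g$ extends to $\osp(N|2)$. In the absence of fields of weight $\frac12$, there is an exact criterion for $N=1$, $N=2$ and small $N=4$ symmetry (Theorem \ref{thm:susy}). It yields an infinite family of $N=4$ classical $W$-algebras (Corollary \ref{cor:N4}).
\end{itemize}

The main idea in the quantum case is to tensor the unknown algebra with a $\beta\gamma$-$bc$ system, and to show that the product has generators with \emph{linear} brackets. The product is then an affine vertex algebra, and reduction removes the added fields again. This reverses the pattern of Losev's decomposition theorem for finite $W$-algebras \cite{Lo} and of inverse Hamiltonian reduction \cite{Ad}. The linearization rests on the cohomology of a Hamiltonian operator with constant coefficients, which we compute by the method of Getzler \cite{Ge} and De Sole and Kac \cite{DSK13}.

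The paper is organized as follows. Section \ref{sec:lie} contains the linear algebra of quadratic Lie superalgebras as $\sll_2$-modules. In section \ref{sec:pva} we show that simple PVAs are freely generated and define their wedge algebras. Section \ref{sec:W} treats Drinfeld--Sokolov reduction. The classification theorems are stated in section \ref{sec:main} and applied to supersymmetry in section \ref{sec:susy}. Section \ref{sec:open} lists open questions. The longer proofs are in the appendix.

\section{Quadratic Lie superalgebras as $\sll_2$-modules}\label{sec:lie}

\subsection{Basic notations}
Vector spaces are superspaces, and vertex algebras and PVAs may have odd elements. Formulas are written for even elements, and the general case follows by the sign rule. Conformal weights $\Delta$ lie in $\frac12\ZZ$ and are unrelated to parity. The operator $\partial$ and the variable $\lambda$ have weight $1$. Isomorphisms preserve weights.

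We fix a basis of $\sll_2$ with $[H,E]=E$, $[H,F]=-F$ and $[E,F]=2H$. In an $\sll_2$-module $\g$, we write $\g(j)$ for the $j$-eigenspace of $H$, and $\g^F$ for the kernel of $F$.

\begin{definition}
An \emph{orthogonal module} is a direct sum $\g$ of finite dimensional irreducible $\sll_2$-modules, each of finite multiplicity, with a nondegenerate even supersymmetric invariant form $(\cdot|\cdot)$.
\end{definition}

For an integer $s\geq0$, let $\Alt^p_s(\g)$ be the space of even skewsymmetric $p$-linear forms $\psi$ on $\g$ with $F\psi=0$ and $H\psi=-s\psi$. Thus $\Alt^p_0(\g)$ consists of the invariant forms. For $\psi\in\Alt^{p+1}_s(\g)$, define $\psi^\sharp:\g^{\otimes p}\to\g$ by
\[
(\psi^\sharp(a_1,\dots,a_p)|b)=\psi(a_1,\dots,a_p,b).
\]
This makes sense even if $\dim\g=\infty$. Indeed, if $a_i$ has spin $j_i$, the right side vanishes when the spin of $b$ exceeds $j_1+\dots+j_p+s$.

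\begin{definition}
Let $A$ be a commutative $\CC$-algebra. A \emph{Lie structure} on $\g$ over $A$ is an element $\phi\in A\otimes\Alt_0^3(\g)$ such that $[a,b]:=\phi^\sharp(a,b)$ satisfies the Jacobi identity. It is \emph{inner} if the action of $\sll_2$ is the adjoint action through a homomorphism $\sll_2\to A\otimes\g$.
\end{definition}

A Lie structure makes $A\otimes\g$ a quadratic Lie superalgebra, that is, one with a nondegenerate invariant form, on which $\sll_2$ acts by derivations. In the inner case the homomorphism is unique, since $\sll_2$ is perfect. We then regard $E,H,F$ as elements of $A\otimes\g$, possibly zero.

\subsection{Conformal spaces}
A \emph{conformal space} is a graded free $\CC[\partial]$-module $R$ with an even form $K(a,b;\lambda)\in\CC[\lambda]$, homogeneous of degree $\Delta(a)+\Delta(b)-1$, such that
\[
K(a,\partial b;\lambda)=\lambda K(a,b;\lambda),\qquad K(b,a;\lambda)=-K(a,b;-\lambda).
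\]
We call $R$ \emph{standard} if it is an orthogonal sum $\bigoplus_{\Delta>0}\CC[\partial]\otimes U_\Delta$, where $U_\Delta$ is finite dimensional of weight $\Delta$, and $K=B_\Delta\lambda^{2\Delta-1}$ on $U_\Delta$ with $B_\Delta$ nondegenerate. The space $U_\Delta$ is canonical: it consists of the elements of weight $\Delta$ orthogonal to all elements of lower weight.

The elements of $R[z]/(\partial+\partial_z)R[z]$ are called \emph{modes}. The class $a_{(n)}$ of $az^n$ defines the functional $b\mapsto\partial_\lambda^nK(a,b;\lambda)|_{\lambda=0}$ on $R$. A mode whose functional is zero is a \emph{wedge mode}. For standard $R$, the wedge modes are spanned by the $a_{(n)}$ with $a\in U_\Delta$ and $0\le n\le2\Delta-2$.

An orthogonal module $\g$ gives a conformal space $R(\g)=\CC[\partial]\otimes\g$, in which $\g(j)$ has weight $1-j$ and
\begin{equation}\label{eq:K}
K(a,b;\lambda)=\lambda(a|b)+\omega(a,b),\qquad\omega(a,b):=(Fa|b).
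\end{equation}
For $a\in\g^F\cap\g(-j)$, let $a_0=a,a_1,\dots,a_{2j}$ be the weight vectors in the module generated by $a$ such that $Fa_i=a_{i-1}$. Put
\[
w_a=\sum_{i=0}^{2j}\partial^ia_i,\qquad R_W=\sum_a\CC[\partial]w_a,\qquad R_E=\CC[\partial]\otimes E\g.
\]

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item There is an orthogonal decomposition $R(\g)=R_W\oplus R_E$, and $R_W$ is standard. Every standard conformal space with $U_{1/2}=0$ is the space $R_W$ of a canonically determined orthogonal module.
\item If $\dim\g<\infty$, then $R_E$ has a homogeneous basis on which $K$ is a constant invertible matrix.
\item The wedge modes of $R_W$ are the elements $e^{-zF}x\in\g[z]$ for $x\in\g$. Under the resulting identification with $\g$, the operator $\partial$ acts as $F$, the weight acts as $-H$, and $(w_a)_{(n)}$ corresponds to $(-1)^nn!\,a_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
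(1) The sum is direct because $\g=\g^F\oplus E\g$ and $a_i\in E\g$ for $i\geq1$. For $b\in\g$, the sum defining $K(b,w_a;\lambda)$ telescopes to $\lambda^{2j+1}(b|a_{2j})$. Since $Ea_{2j}=0$, this vanishes for $b\in E\g$. Hence $K(w_b,w_a;\lambda)=\lambda^{2j+1}(b|a_{2j})$, and $R_W$ is standard. Conversely, this formula determines an invariant form on $\bigoplus_\Delta U_\Delta\otimes S^{2\Delta-2}\CC^2$. It is supersymmetric, since the forms on both tensor factors have symmetry $(-1)^{2\Delta}$.

(2) The radical of $\omega$ is $\g^F$, so $\omega$ is nondegenerate on $E\g$. Define an operator $M$ on $E\g$ by $(a|b)=\omega(a,Mb)$. It is skew for $\omega$ and raises the $H$-eigenvalue by $1$, so it is nilpotent. The elements $\xi_a=(1+\partial M)^{-1/2}a$ satisfy $K(\xi_a,\xi_b;\lambda)=\omega(a,b)$.

(3) For $n\leq2j$ we have $(w_a)_{(n)}=\sum_i(-\partial_z)^iz^n\,a_i=(-1)^nn!\,e^{-zF}a_n$, and $\partial$ acts on modes as $-\partial_z$.
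\end{proof}

\section{Free fields and simple Poisson vertex algebras}\label{sec:pva}

\subsection{Free field algebras}
For a conformal space $R$, let $\FF(R)$ be the vertex algebra, or the PVA, freely generated by $R$ with $\lambda$-bracket $K$. In the vertex algebra case the operators $a_{(-1)}$, $a\in R$, commute. So in both cases $\FF(R)$ is identified with the symmetric algebra $S(R)$, on which $\partial$ and the $a_{(n)}$ with $a\in R$, $n\geq0$, act by derivations. For standard $R$ of finite rank, these are the nondegenerate generalized free field algebras of \cite{CL}. We put
\[
\FF_\g=\FF(R_W),\qquad\BB=\FF(R_E),\qquad\text{so that}\quad\FF(R(\g))=\FF_\g\otimes\BB.
\]
By Lemma \ref{lem:linear} (2), $\BB$ is a system of $\beta\gamma$ fields and free fermions.

\begin{lemma}[cf.\ \cite{GS}]\label{lem:split}
Let $V$ be a vertex algebra or a PVA over $A$. Let $\xi_1,\dots,\xi_r\in V$ have $\lambda$-brackets forming a constant invertible complex matrix. Assume that each element of $V$ is killed by all sufficiently long products of the $\xi_{i(n)}$, $n\geq0$. Then $V$ is the tensor product of the free field algebra generated by the $\xi_i$ and its commutant.
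\end{lemma}
\begin{proof}
The $\xi_{i(n)}$, $n\geq0$, and the multiplications by the $\partial^n\xi_i$ generate a Weyl--Clifford algebra. By the algebraic Stone--von Neumann theorem, $V$ is the tensor product of its Fock module and the joint kernel of the $\xi_{i(n)}$, $n\geq0$. This kernel is the commutant.
\end{proof}

In a positively graded algebra, fields of weight $\frac12$ with a nondegenerate form therefore split off as a tensor factor. For this reason we usually assume that there are none.

\subsection{Simple Poisson vertex algebras}
We consider graded PVAs $P=\bigoplus_{\Delta\geq0}P_\Delta$ with $P_0=\CC$ and $\dim P_\Delta<\infty$. Let $P_+=\bigoplus_{\Delta>0}P_\Delta$. By the Leibniz rule, the component of $\{a_\lambda b\}$ in $P_0[\lambda]$ defines a form $K$ on $R(P):=P_+/P_+^2$.

\begin{definition}
Such a PVA is \emph{nondegenerate} if it is freely generated as a differential algebra and $R(P)$ is a standard conformal space. It is \emph{of strong CFT type} if it has a conformal vector $L$ such that
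\[
\{L_\lambda L\}=(\partial+2\lambda)L+\tfrac{c}{12}\lambda^3,\qquad L_{(0)}=\partial,\qquad L_{(1)}|_{P_\Delta}=\Delta,\qquad L_{(2)}P_1=0.
\]
\end{definition}

The Lie superalgebra of modes $\fa=P[z]/(\partial+\partial_z)P[z]$ acts on $P$ by derivations of the product. Let $\fa_0\subset\fa$ be the stabilizer of $P_+$. The next proof is the usual coinduction argument for transitive Lie algebras.

\begin{proposition}\label{prop:simple}
A PVA of strong CFT type is simple if and only if it is nondegenerate.
\end{proposition}
\begin{proof}
The modes $L_{(0)},L_{(1)},L_{(2)}$ lie in $\fa_0$ and satisfy the relations of $\sll_2$. As its weights are at least $\frac12$, the $\sll_2$-module $P_+$ is a direct sum of irreducible Verma modules. So $R(P)=\CC[\partial]\otimes U$ for a graded subspace $U\subset P_+\cap\ker L_{(2)}$. For $a,b\in U$ and $n=\Delta(a)+\Delta(b)-2\in\ZZ_{\geq0}$, we have
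\[
0=L_{(2)}a_{(n)}b=(\Delta(a)-\Delta(b))\,a_{(n+1)}b.
\]
Thus different weight spaces of $U$ are orthogonal. Let $U'$ be a graded complement in $U$ to the radical of $K$. Then $\fa/\fa_0$ has a basis of modes $a_{(n)}$ with $a\in U'$ and $n\geq2\Delta(a)-1$. On $\bigoplus_rP_+^r/P_+^{r+1}$ these modes induce derivations of degree $-1$, which pair perfectly with $\CC[\partial]\otimes U'$. Hence the map $S(\CC[\partial]\otimes U')\to P$ is injective.

Let $\eta:P\to P_0$ be the projection, and let $I$ be the set of $x\in P$ with $\eta(Dx)=0$ for all $D$ in the enveloping algebra $\mathcal U(\fa)$. It is a proper PVA ideal, so $I=0$ if $P$ is simple. Since $\eta\circ\fa_0=0$, the space $P$ then embeds in the graded dual of $\mathcal U(\fa)/\fa_0\,\mathcal U(\fa)$. By the PBW theorem, this dual has the same graded dimension as $S(\CC[\partial]\otimes U')$. Therefore $P=S(\CC[\partial]\otimes U')$ and $U=U'$.

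Conversely, let $P$ be nondegenerate and $x\neq0$. Applying the above modes so as to differentiate the term of lowest polynomial degree in $x$, we obtain an element with $\eta\neq0$. Ideals are graded by $L_{(1)}$, so the ideal generated by $x$ contains $1$.
\end{proof}

\subsection{The wedge algebra}
Let $\fa_1\subset\fa_0$ be the image of $P_+^2[z]$. The bracket of $\fa$ can be written as
\begin{equation}\label{eq:modes}
[x,bz^n]=\sum_{r\geq0}\frac1{r!}\big((\partial_z^rx)\,b\big)z^{n+r},\qquad x\in\fa,\ b\in P.
\end{equation}
The subalgebra $\fa_0$ is stable under $\partial_z$, because $\partial_zx$ acts as $-[\partial,x]$. So $\fa_1$ is an ideal of $\fa_0$.

\begin{definition}[cf.\ \cite{BW,FOT}]
The \emph{wedge algebra} of $P$ is the Lie superalgebra $\g(P)=\fa_0/\fa_1$.
\end{definition}

Let $P$ be nondegenerate. Then $\g(P)$ is the space of wedge modes of $R(P)$, and its bracket is induced by the linear terms of the $\lambda$-brackets of the generators. Fields of weight $\frac12$ do not contribute to it. By Lemma \ref{lem:linear}, $\g(P)$ is canonically an orthogonal module.

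\section{$W$-algebras of quadratic Lie superalgebras}\label{sec:W}

In this section $\dim\g<\infty$, and $\phi$ is a Lie structure over $A$. Let $V(\phi)$ be the vertex algebra over $A$ freely generated by $R(\g)$ with
\begin{equation}\label{eq:affine}
[a_\lambda b]=[a,b]+\lambda(a|b)+\omega(a,b),\qquad a,b\in\g.
\end{equation}
Let $\n=\bigoplus_{j>0}\g(j)$, with a homogeneous basis $\{u_\alpha\}$. Introduce free fields $\Phi_a$, $a\in\g(\frac12)$, with $[\Phi_a{}_\lambda\Phi_b]=-\omega(a,b)$, and set $\Phi_a=0$ for $a\in\g(j)$, $j\geq1$. Then $a\mapsto a+\Phi_a$ realizes the current algebra of $\n$ at level zero. Let $C(\phi)$ be the tensor product of $V(\phi)$, the fields $\Phi_a$ and the ghosts $b_{u_\alpha},c^\alpha$ of $\n$. It contains the BRST element
\[
q=\sum_\alpha c^\alpha(u_\alpha+\Phi_{u_\alpha})-\frac12\sum_{\alpha,\beta}c^\alpha c^\beta b_{[u_\alpha,u_\beta]},
\]
of weight $1$ and ghost number $1$. The \emph{Drinfeld--Sokolov reduction} is $W(\phi)=H(C(\phi),q_{(0)})$. The same construction with PVAs gives the classical reduction $\WW(\phi)$.

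If $\phi$ is inner, the shifted currents $a+(F|a)$ show that $V(\phi)$ is the affine vertex algebra whose level is the form $(\cdot|\cdot)$. Then $C(\phi)$ is the complex of \cite{KRW}, up to a rescaling of $F$. In particular, for a basic Lie superalgebra with $k\neq0$ times its normalized form, we recover $W^k(\g,F)$ and $\WW^k(\g,F)$.

\begin{proposition}[{\cite[Theorem 4.1]{KW}}, \cite{DSK06}]\label{prop:KW}
The algebras $W(\phi)$ and $\WW(\phi)$ are concentrated in ghost number zero. They are freely generated over $A$, with one generator of weight $1+j$ for each basis element of $\g^F\cap\g(-j)$. Their formation commutes with base change.
\end{proposition}
\begin{proof}
The references treat simple $\g$ over $\CC$. We recall the argument, which uses only the Jacobi identity, the invariance of the form and the cocycle property of $\omega$.

The complex is a tensor product $C_+\otimes C_-$. Here $C_+$ is generated by the $b_a$ and their differentials, and has cohomology $A$. The subcomplex $C_-$ is generated by the $c^\alpha$, the $\Phi_a$, and currents $\hat a=a+(\text{ghost bilinear})$ for $a\in\g(j)$, $j\leq0$. All these have positive weight. Filter $C_-$ decreasingly by the number of factors plus twice the number of derivatives. This filtration is finite in each weight. The associated graded differential is induced by the map $\bigoplus_{j\leq1/2}\g(j)\to\n^*$, $a\mapsto\pm\omega(\cdot,a)$, which is surjective with kernel $\g^F$. So its cohomology is $A\otimes S(\CC[\partial]\otimes\g^F)$, in ghost number zero, and the assertions follow.
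\end{proof}

Let $(A,\m)$ now be local with residue field $\CC$. A \emph{deformation} of a graded vertex algebra $V_0$ is a graded vertex algebra $V$ over $A$, with free weight spaces and an identification $V/\m V=V_0$. Isomorphisms of deformations are the identity modulo $\m$.

\begin{proposition}\label{prop:decomp}
We have $W(0)=\FF_\g$. Suppose that $A$ is Artinian and $\phi\equiv0\pmod\m$.
\begin{enumerate}
\item There is a deformation $Z$ of $\FF_\g$ and an isomorphism of deformations $V(\phi)\simeq Z\otimes\BB$.
\item For any such $Z$, there is an isomorphism of deformations $W(\phi)\simeq Z$.
\end{enumerate}
The same statements hold for PVAs.
\end{proposition}
\begin{proof}
See section \ref{app:decomp}.
\end{proof}

\section{Classification of classical and quantum $W$-algebras}\label{sec:main}

\subsection{Classical $W$-algebras}

\begin{theorem}\label{thm:classical}
\begin{enumerate}
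\item The map $P\mapsto\g(P)$ is a bijection between isomorphism classes of nondegenerate PVAs with $P_{1/2}=0$ and isomorphism classes of orthogonal modules with a Lie structure $\phi$ over $\CC$.
\item $P$ is of strong CFT type if and only if $\phi$ is inner. The conformal vector is then unique.
\item $P$ is finitely generated if and only if $\dim\g(P)<\infty$. In that case $P\simeq\WW(\phi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See section \ref{app:classical}.
\end{proof}

The theorem includes algebras of $W_\infty$ type, such as the reductions of matrices of complex size in \cite{KM}. Together with Proposition \ref{prop:simple} and Lemma \ref{lem:split}, it gives the following.

\begin{corollary}\label{cor:classical}
The simple, finitely generated PVAs of strong CFT type are exactly the algebras $\WW(\phi)\otimes\FF$, where $\phi$ is an inner Lie structure on a finite dimensional orthogonal module and $\FF$ is generated by free fields of weight $\frac12$ with a nondegenerate form.
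\end{corollary}

\subsection{Quantum $W$-algebras}

\begin{theorem}\label{thm:quantum}
Let $\dim\g<\infty$, and let $(A,\m)$ be a complete Noetherian local $\CC$-algebra with residue field $\CC$.
\begin{enumerate}
\item Every deformation of the vertex algebra $\FF_\g$ over $A$ is isomorphic to $W(\phi)$ for a Lie structure $\phi$ over $A$ with $\phi\equiv0\pmod\m$.
\item Two such deformations $W(\phi)$ and $W(\phi')$ are isomorphic if and only if $\phi$ and $\phi'$ are conjugate by an $\sll_2$-equivariant isometry of $A\otimes\g$ which is the identity modulo $\m$.
\end{enumerate}
\end{theorem}
\begin{proof}
See section \ref{app:quantum}.
\end{proof}

The formal statement has a consequence for actual complex values of the parameters.

\begin{corollary}
Let $V$ be a graded vertex algebra over a finitely generated $\CC$-algebra $A_0$, freely generated by finitely many fields of weight at least $1$. Suppose that its fiber at a closed point $s_0$ is a nondegenerate generalized free field algebra. Then, in a Zariski neighborhood of $s_0$, every closed fiber is isomorphic to $W(\phi)$ for some Lie structure $\phi$ over $\CC$.
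\end{corollary}
\begin{proof}
Theorem \ref{thm:quantum} gives an isomorphism with some $W(\phi)$ over the completion $A$ of $A_0$ at $s_0$. Both algebras are freely and finitely generated. So $\phi$, the isomorphism and its inverse are defined over a finitely generated $A_0$-subalgebra $A_1\subset A$. The image of $\operatorname{Spec}A_1\to\operatorname{Spec}A_0$ is constructible. By faithful flatness of completion it contains all generizations of $s_0$, hence a neighborhood of $s_0$. Now specialize, using Proposition \ref{prop:KW}.
\end{proof}

A \emph{quantization} of $P$ is a graded vertex algebra $V$ over $\CC[[\hbar]]$, with free weight spaces of finite rank, such that $V/\hbar V$ is commutative and equals $P$ with the bracket $\hbar^{-1}[\cdot{}_\lambda\cdot]$. This is the formal version of a $W$-algebra with a classical limit, as considered in \cite{BW}. We put $\ep=\hbar^{1/2}$.

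\begin{corollary}\label{cor:quantization}
Let $P$ be a simple, finitely generated PVA of strong CFT type with $P_{1/2}=0$, and let $V$ be a quantization of $P$. There is an inner Lie structure $\phi_\ep$ over $\CC[[\ep]]$, deforming that of $\g(P)$, such that $V\simeq W(\ep\phi_\ep)$ over $\CC((\ep))$. Thus $V$ is the quantum $W$-algebra of the Lie superalgebra $\phi_\ep$ at level $\hbar^{-1}(\cdot|\cdot)$.

If the Killing form of $\g(P)$ is nondegenerate, with simple ideals $\g_i$, then over $\CC((\ep))$
\[
V\simeq\bigotimes_iW^{k_i}(\g_i,F_i),\qquad k_i\in\hbar^{-1}\CC[[\ep]]^\times,
\]
where $F_i$ is the component of $F$ in $\g_i$.
\end{corollary}
\begin{proof}
Let $\g=\g(P)$. Write the $\lambda$-bracket of the generators of $P$ as $\sum_r\pi_r$, with $\pi_r$ of polynomial degree $r$. Lifts $v_i$ of these generators freely generate $V$. The elements $u_i=v_i/\ep$ satisfy
\[
[u_i{}_\lambda u_j]=K(u_i,u_j;\lambda)+\ep\,\pi_1(u_i,u_j;\lambda)+O(\ep^2)
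\]
in the $\CC[[\ep]]$-span $V'$ of the ordered monomials in the $\partial^nu_i$. As weights are positive, the usual reordering procedure \cite{DSK05} shows that $V'$ is a vertex subalgebra. It is a deformation of $\FF_\g$, so $V'\simeq W(\ep\phi_\ep)$ by Theorem \ref{thm:quantum}. By Lemma \ref{lem:first}, $\phi_0$ is the Lie structure of $\g(P)$.

Let $\rho_0:\sll_2\to\g$ implement the action for $\phi_0$. Modulo $\ep$, the map $x\mapsto x-\rho_0(x)$ is a homomorphic section of $\sll_2[[\ep]]\ltimes\g[[\ep]]\to\sll_2[[\ep]]$. Since $H^2(\sll_2,\g)=0$, it lifts to a homomorphic section $\sigma$. The action of $\sigma(\sll_2)$ on $\g[[\ep]]$ vanishes modulo $\ep$, and therefore vanishes, because $\sll_2$ is perfect. So the homomorphism $x\mapsto x-\sigma(x)$ shows that $\phi_\ep$ is inner.

If the Killing form is nondegenerate, its Casimir operator gives $H^2(\g,\g)=0$. Also $H^1(\sll_2,\g)=0$. Hence a change of basis makes the bracket and the $\sll_2$-embedding independent of $\ep$. The form is then a unit multiple of the normalized form on each $\g_i$.
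\end{proof}

\section{Supersymmetric structures on $W$-algebras}\label{sec:susy}

A PVA of strong CFT type is \emph{superconformal} of a given kind if it receives a homomorphism from the corresponding superconformal Lie conformal algebra, sending the Virasoro element to $L$ and central elements to scalars. By $N$-extended we mean the $N_K=N$ algebra of \cite{HK}, which is the one used in \cite{RSS23}. Its modes $L_0$, $L_{\pm1}$, $G^i_{\pm1/2}$, $J^{ij}_0$ span $\osp(N|2)$.

For $\kk=\osp(1|2)$, $\sll(2|1)$, $\psl(2|2)$, let $\cS(\kk)$ be the $N=1$, $N=2$, small $N=4$ algebra, respectively. The analogous modes of $\cS(\kk)$ span $\kk$. Its generators are $L$, supercurrents $G^v$ for $v\in\kk(-\frac12)$, and currents $J^a$ for $a\in\kk^{\sll_2}$. In each case we fix $\sll_2\subset\osp(1|2)\subset\kk$.

\begin{theorem}\label{thm:susy}
Let $P$ be a simple PVA of strong CFT type, and let $\g=\g(P)$.
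\begin{enumerate}
\item If $P$ is $N$-extended superconformal, then $\sll_2\to\g$ extends to a homomorphism $\osp(N|2)\to\g$. If $P$ is also finitely generated, it is the reduction of $\g$ for this homomorphism, tensored with free fields of weight $\frac12$.
\item Let $P_{1/2}=0$, and let $\kk$ be one of the three algebras above. Then $P$ is $\cS(\kk)$-superconformal if and only if $\sll_2\to\g$ extends to a homomorphism $\kk\to\g$ for which $\osp(1|2)$ has zero centralizer in $\g$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Consider any finite dimensional subalgebra of $\fa$ containing $L_{(0)},L_{(1)},L_{(2)}$. Its elements of nonnegative weight preserve $P_+$. By $\sll_2$-theory, the others are obtained from these by applying $\ad L_{(2)}$. So the subalgebra lies in $\fa_0$ and maps to $\g$. The last assertion is Corollary \ref{cor:classical}.

(2) By the same argument, a superconformal structure gives a homomorphism $\kk\to\g$. Conversely, suppose that such an extension is given. There are no products in weights less than $2$, so it determines elements $J^a\in P_1$ and $G^v\in P_{3/2}$ through their modes. They are primary for $L$.

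By Corollary \ref{cor:exact}, the linear terms of the brackets of the generators of $P$ are $\iota_W\phi+\delta y$, with $y$ quadratic. Here $y$ vanishes in weights less than $2$. Hence, modulo $P_+^2$, the brackets of the $J^a$ and $G^v$ are given by $K+\iota_W\phi$, and $L\equiv w_F$. On these elements $\iota_W\phi$ depends only on $\kk$, while $K$ is linear in the restriction of the form to $\kk$, which is unique up to a scalar. The same description applies to the PVA freely generated by $\cS(\kk)$ with $c\neq0$. So $L,G^v,J^a$ satisfy the relations of $\cS(\kk)$, except for an extra term $X(v,v')\in S^2(P_1)$ in $G^v_{(0)}G^{v'}$, symmetric in $v,v'$.

Let $G=G^v$ correspond to $\osp(1|2)$, normalized so that $G_{(0)}G=2L+X$ with $X=X(v,v)$. The vectors obtained from $v$ by scaling and by $\exp(\ad\kk^{\sll_2})$ are dense in $\kk(-\frac12)$. The automorphisms $\exp J^a_{(0)}$ fix $L$. So, by polarization, all $X(v,v')$ vanish if and only if $X=0$.

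For $a\in P_1$, put $Ta=X_{(1)}a=a_{(1)}X$. As the form on $P_1$ is nondegenerate, $X=0$ if and only if $T=0$. We have $G_{(1)}a\in P_{1/2}=0$ and $X_{(0)}a\equiv\partial Ta$ modulo $P_+^2$. The Jacobi identity gives
\[
G_{(1)}G_{(0)}a=2a+Ta,\qquad G_{(0)}G_{(0)}a\equiv\partial\big(a+\tfrac12Ta\big)\pmod{P_+^2}.
\]
Identify $P_1$ with $\g^{\sll_2}$ by $a\mapsto a_{(0)}$, and put $S=\ad G_{(1)}\ad G_{(0)}$. In $\g$ we obtain
\[
Sa=(G_{(0)}G_{(0)}a)_{(1)}+(G_{(1)}G_{(0)}a)_{(0)}=a+\tfrac12Ta.
\]
So $X=0$ if and only if $S=1$ on $\g^{\sll_2}$. The relations $[G_{(0)},G_{(1)}]=2L_{(1)}$ and $[G_{(0)},G_{(0)}]=2L_{(0)}$ in $\g$ give $[G_{(0)},Sa]=[G_{(0)},a]$. Thus $a-Sa$ centralizes $\osp(1|2)$. On the other hand, $S$ vanishes on the centralizer. Hence $S=1$ exactly when the centralizer is zero.
\end{proof}

For the principal embedding in $\sll(n+1|n)$, part (2) recovers the $N=2$ structure of \cite{RSS23}. For basic Lie superalgebras, the existence of the $N=1$ structure is also known from SUSY Hamiltonian reduction, see \cite[\S1]{CKLSS}. The case $\kk=\psl(2|2)$ gives the following family.

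\begin{corollary}\label{cor:N4}
Let $n\geq1$ and $k\neq0$, and let $F\in\psl(2n|2n)$ have Jordan type $(n+1,n-1\,|\,n,n)$. Then $\WW^k(\psl(2n|2n),F)$ is small $N=4$ superconformal.
\end{corollary}
\begin{proof}
The $\sll(2|2)$-module $Y=S^n(\CC^{2|2})$ has dimension $(2n|2n)$, and the center acts on it by scalars. This gives $\psl(2|2)\to\psl(Y)$, and the $\sll_2$ acting on $\CC^{2|0}$ has the stated Jordan type. By complete reducibility, $Y$ is therefore a sum of two irreducible $\osp(1|2)$-modules, of dimensions $(n+1|n)$ and $(n-1|n)$. The two projections span the centralizer in $\mathfrak{gl}(Y)$ and have supertraces $1$ and $-1$. So the centralizer in $\sll(Y)$ consists of scalars, and the centralizer in $\psl(Y)$ is zero.
\end{proof}

We finally show that the weights of the generators can determine the algebra.

\begin{corollary}
Let $P$ be a simple, finitely generated PVA of strong CFT type with $P_{1/2}=0$.
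\begin{enumerate}
\item If $P$ is purely even, $P_1=0$ and $\dim P_2=1$, then $\g(P)$ is a simple Lie algebra. If the generators have weights $2,3,\dots,n$, then $P$ is a principal $W$-algebra of $\sll_n$.
\item If $P$ is $N=2$ superconformal and $\dim P_1=1$, then $\g(P)$ is a simple Lie superalgebra. If the generators have the same weights and parities as those of the principal $W$-algebra of $\sll(n+1|n)$, then $P$ is that algebra at some level $k\neq0$.
\end{enumerate}
In these two special cases, every quantization of $P$ is the corresponding quantum principal $W$-algebra over $\CC((\ep))$.
\end{corollary}
\begin{proof}
Put $\g=\g(P)$, and let $\kk\subset\g$ be $\sll_2$ in (1) and $\sll(2|1)$ in (2). One irreducible $\sll_2$-module occurs exactly once in $\g$ and lies in $\kk$: the adjoint module in (1), the trivial one in (2). Also $\g$ is completely reducible without invariants over $\sll_2$, respectively $\osp(1|2)$. Let $I$ be a maximal ideal. Then $\kk$ acts nontrivially on $\g/I$, so $\kk\cap I=0$. The distinguished module thus occurs in $I^\perp\simeq(\g/I)^*$, whence $\kk\subset I^\perp$. Since $[I^\perp,I]=0$, we get $I=0$.

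For the weights $2,\dots,n$ we have $\dim\g=n^2-1$, which excludes the exceptional types. In a classical type, $\g^{\sll_2}=0$ and the multiplicity one of the adjoint module force $F$ to be principal. The exponents then give $\g=\sll_n$.

In the special case of (2), $\g$ has the same $\sll_2$-content as $\sll(n+1|n)$. So $\operatorname{sdim}\g=0$ and $\operatorname{str}(\ad H)^2\neq0$. By the classification of simple Lie superalgebras with nondegenerate Killing form \cite{K}, $\g$ is $\sll(r+1|r)$ or is orthosymplectic. In the first case $r=n$, and $\dim\g^{\sll_2}=1$ forces $F$ to be principal. In the second case, as the centralizer of $\osp(1|2)$ is zero, the natural module is an orthogonal sum of distinct irreducible $\osp(1|2)$-modules. Each nontrivial summand contributes a copy of the adjoint module of $\osp(1|2)$, which occurs only once in $\g$. So the Jordan blocks of $F$ have sizes $j+1$, $j$ and possibly $1$. Now $\g^{\sll_2}\neq0$ requires a repeated size. Thus $j=1$ and $\g=\osp(2|2)\simeq\sll(2|1)$.

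The last assertion follows from Corollary \ref{cor:quantization}.
\end{proof}

\section{Open questions}\label{sec:open}

Our quantum results require a free field limit or a simple classical limit. They say nothing about algebras that exist only at isolated central charges, or about the orbifolds and cosets of \cite{dBFH}, which are not freely generated. It would be interesting to know whether a self-dual, simple vertex operator algebra that is freely and finitely generated must be a reduction, up to free fields, without any assumption on a limit.

Theorem \ref{thm:classical} allows infinitely many generators, but Theorem \ref{thm:quantum} does not. We do not know which infinite dimensional Lie structures can be quantized. An answer would give a uniform approach to the universal algebras of \cite{Lin,CKLSS}.

Finally, we have proved Corollary \ref{cor:N4} only for classical $W$-algebras, and we expect it to hold for quantum ones. The $N=3$ and large $N=4$ algebras contain fields of weight $\frac12$, so a criterion like Theorem \ref{thm:susy} (2) for them must involve the free field factor as well.

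\appendix
\section{Proofs of the structure and classification theorems}

\subsection{Cohomology of free fields}
Let $R'$ be an orthogonal direct summand of a conformal space $R$. Then $S(R)$ is a module over the abelian Lie conformal algebra $R'$. Let $C^\bullet(R',R)$ be the even part of its cochain complex \cite{BKV,DSK13}, and put $C^\bullet(R)=C^\bullet(R,R)$. Thus $C^0$ is the even part of $S(R)/\partial S(R)$. For $p\geq1$, a cochain is a sesquilinear map
\[
Q(a_1,\dots,a_p;\lambda_1,\dots,\lambda_{p-1})\in\CC[\lambda_1,\dots,\lambda_{p-1}]\otimes S(R),\qquad a_i\in R',
\]
which is skewsymmetric with the convention $\lambda_p=-\lambda_1-\dots-\lambda_{p-1}-\partial$. Up to overall signs, the first differentials are
\begin{align*}
(\delta Y)(a)&=Y_{(0)}a,\qquad(\delta y)(a,b;\lambda)=[a_\lambda y(b)]+[y(a)_\lambda b],\\
(\delta Q)(a,b,c;\lambda,\mu)&=[a_\lambda Q(b,c;\mu)]-[b_\mu Q(a,c;\lambda)]-[Q(a,b;\lambda)_{\lambda+\mu}c].
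\end{align*}
These are the same in the vertex algebra $\FF(R)$ and in the PVA $\FF(R)$. A cochain has \emph{shift} $s$ if its values have weight $\sum_i\Delta(a_i)-p+1+s$. The differential preserves the shift and lowers the polynomial degree by one.

For $\psi\in\Alt^{p+1}_s(\g)$, let $\iota\psi\in C^p(R(\g))$ be the sesquilinear extension of $\psi^\sharp$. It has shift $s$. Let $\iota_W\psi\in C^p(R_W)$ be obtained by restricting its arguments to $R_W$ and projecting its values along $R_E$.

\begin{lemma}\label{lem:key}
Let $p\geq1$ and $s\geq0$ be integers.
\begin{enumerate}
\item If $\dim\g<\infty$, then $H^p(R_E,R(\g))=0$.
\item If $\dim\g<\infty$, then $\iota$ is an isomorphism from $\Alt_s^{p+1}(\g)$ to the part of $H^p(R(\g))$ of shift $s$.
\item For any orthogonal module, $\iota_W$ is an isomorphism from $\Alt_s^{p+1}(\g)$ to the part of $H^p(R_W)$ of shift $s$.
\end{enumerate}
\end{lemma}
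\begin{proof}
Suppose that $R'$ has a finite homogeneous basis $\{u_i\}$. Introduce variables $\theta^i$ of opposite parity and of weight $1-\Delta(u_i)$, and let $\Omega=S(R)[\partial^n\theta^i]$, graded by the degree in $\theta$. Let $\delta$ be the odd derivation commuting with $\partial$ such that
\[
\delta\theta^i=0,\qquad\delta b=\sum_iK(u_i,b;\partial)\theta^i\quad(b\in R).
\]
Replacing an argument $u_i$ and the power $\lambda^n$ attached to it by $\partial^n\theta^i$ identifies the cochain complex with $\Omega/\partial\Omega$ \cite{BKV,DSK13}. Shift $s$ corresponds to weight $s+1$. There is an exact sequence of complexes
\begin{equation}\label{eq:ses}
0\to\Omega/\CC\xrightarrow{\ \partial\ }\Omega\to\Omega/\partial\Omega\to0.
\end{equation}
Moreover, $\Omega$ is the symmetric algebra of a two-term complex, so its cohomology is the symmetric algebra of the kernel and cokernel.

(1) Here $\delta$ kills $R_W$ and maps $R_E$ isomorphically onto the span of the $\partial^n\theta^i$. So $H^p(\Omega)=0$ for $p\geq1$, and \eqref{eq:ses} gives the claim.

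(2) Take the $u_i$ to be a basis of $\g$, and put $\theta=\sum_i\theta^iu_i$. By \eqref{eq:K}, $\delta b=(\partial\theta+F\theta|b)$. Hence $\delta$ is injective on $R(\g)$, and its cokernel has the basis $\theta^i$, with $\partial\theta=-F\theta$. So $H^p(\Omega)$ is the space of skewsymmetric $p$-forms $\psi(\theta,\dots,\theta)$ on $\g$. On it $\partial$ acts as $F$, and the weight as $-H$. With subscripts denoting weights, \eqref{eq:ses} gives an exact sequence
\[
H^p(\Omega)_s\xrightarrow{F}H^p(\Omega)_{s+1}\to H^p(\Omega/\partial\Omega)_{s+1}\to H^{p+1}(\Omega)_s\xrightarrow{F}H^{p+1}(\Omega)_{s+1}.
\]
As $s\geq0$, the first map is surjective by $\sll_2$-theory. So the connecting map identifies the cohomology in question with $\Alt_s^{p+1}(\g)$. For $\psi$ in this space, the natural representative of $\iota\psi$ in $\Omega$ has differential a nonzero multiple of
\[
\psi(\theta,\dots,\theta,\partial\theta+F\theta)=\tfrac1{p+1}\,\partial\big(\psi(\theta,\dots,\theta)\big),
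\]
where we used $F\psi=0$. Thus $\iota\psi$ is a cocycle, and the connecting map sends it to a fixed nonzero multiple of $\psi$.

(3) If $\dim\g<\infty$, the complex $\Omega$ of $R(\g)$ is the tensor product of those of $R_W$ and $R_E$, and the latter has cohomology $\CC$. Projection to the first factor is therefore a quasi-isomorphism. By \eqref{eq:ses} it remains one modulo $\partial$, and (3) follows from (2).

In general, assign to a cochain the multidegree which counts, for each $\Delta$, its arguments and the factors of its value in $\CC[\partial]\otimes U_\Delta$. The differential preserves it. For fixed arguments and shift, the values lie in a finite dimensional space. So the complex of shift $s$ is the direct product of its multihomogeneous components. The space $\Alt_s^{p+1}(\g)$ is the corresponding product, and each component involves only a finite dimensional summand of $\g$.
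\end{proof}

A cochain $Q$ of polynomial degree one induces an operation on modes, in the same way as a $\lambda$-bracket:
\[
(a_1h_1,\dots,a_ph_p)\mapsto Q(a_1,\dots,a_p;\partial_{z_1},\dots,\partial_{z_{p-1}})\,h_1(z_1)\cdots h_p(z_p)\big|_{z_i=z}.
\]

\begin{corollary}\label{cor:exact}
Let $Q\in C^p(R_W)$ be a cocycle of shift $s$ and polynomial degree $r$, where $p\geq1$ and $s\geq0$. If $r\neq1$, then $Q$ is exact. If $r=1$, then $Q$ is cohomologous to a unique $\iota_W\psi$, and it induces the operation $\psi^\sharp$ on wedge modes.
\end{corollary}
\begin{proof}
In view of Lemma \ref{lem:key} (3), only the last assertion needs proof. Each term of a coboundary is the action \eqref{eq:modes} of one of its arguments. Wedge modes and their $z$-derivatives act by zero on $S(R_W)$, so coboundaries vanish on wedge modes. The cochain $\iota\psi$ acts pointwise on $\g[z]$, and
\[
\psi^\sharp(e^{-zF}x_1,\dots,e^{-zF}x_p)=e^{-zF}\psi^\sharp(x_1,\dots,x_p).
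\]
This is a mode of $R_W$ by Lemma \ref{lem:linear} (3), so $\iota_W\psi$ acts in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decomp}}\label{app:decomp}
Here and in the next section, we choose ideals $\m=I_1\supset I_2\supset\cdots$ refining the $\m$-adic filtration, such that each nonzero quotient $I_n/I_{n+1}$ is spanned by one element $t=t_n$. In step $n$ we work modulo $I_{n+1}$, where $t\m=0$. The corrections made in that step vanish modulo $I_n$. The arguments of this section apply equally to PVAs.

\subsubsection{The case $\phi=0$}
We have $C(0)=\FF_\g\otimes\FF(R_0)$, where $R_0$ is generated by $R_E$, the $\Phi_a$ and the ghosts. The BRST element $q_0=\sum_\alpha c^\alpha(u_\alpha+\Phi_{u_\alpha})$ lies in $\FF(R_0)$, since $\n\subset E\g$. Its zero mode $d_0$ is induced by a differential on $R_0$. Modulo $\partial$, this is the complex
\[
\n\to E\g\oplus\g(\tfrac12)\to\n^*.
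\]
The first map is injective, and the second is its transpose for a nondegenerate form. Since $\dim\g^F=\dim\g(0)+\dim\g(\frac12)$, the middle term has dimension $2\dim\n$. So this complex is exact, and $R_0$ is acyclic by the graded Nakayama lemma. Hence $H(\FF(R_0))=\CC$ and $W(0)=\FF_\g$. The analogue of \eqref{eq:ses} also gives
\begin{equation}\label{eq:H1}
H^1\big(C(0)/\partial C(0),d_0\big)=0.
\end{equation}

\subsubsection{Proof of (1)}
Let $\xi_i$ be the basis of $R_E$ from Lemma \ref{lem:linear} (2), with constant brackets $\omega_{ij}$. Suppose that it has homogeneous lifts to $V(\phi)$ with the same brackets modulo $I_n$. Modulo $I_{n+1}$, write $[\xi_i{}_\lambda\xi_j]=\omega_{ij}+tQ(\xi_i,\xi_j;\lambda)$. By the Jacobi identity, $Q$ is a cocycle in $C^2(R_E,R(\g))$. Lemma \ref{lem:key} (1) gives $Q=\delta y$, and we replace $\xi_i$ by $\xi_i-ty(\xi_i)$.

We obtain lifts with brackets $\omega_{ij}$. The nilpotency condition of Lemma \ref{lem:split} holds on each $I_nV(\phi)/I_{n+1}V(\phi)$. It therefore holds on $V(\phi)$, since the modes commute and almost all of them kill a given element. Thus $V(\phi)=Z\otimes\BB$. The weight spaces of $Z$ are direct summands of free modules, hence free, and $Z/\m Z=\FF_\g$.

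\subsubsection{Proof of (2)}
Now $C:=C(\phi)=Z\otimes\FF(R_0)$ and $q\equiv1\otimes q_0$ modulo $\m$. The module $C/\partial C$ is free, because $\partial:C/A\to C$ is injective modulo $\m$. Suppose that $q\equiv1\otimes q_0+tX$ modulo $\partial C+I_{n+1}C$, with $X\in C(0)$. Both $q$ and $1\otimes q_0$ have square zero in the Lie superalgebra $C/\partial C$. So $X$ is a cocycle in $C(0)/\partial C(0)$. By \eqref{eq:H1}, $X\equiv d_0Y$ for an even $Y$ of weight $1$ and ghost number $0$. Lift $Y$ to $C$. The automorphism $\exp(tY_{(0)})$ removes the term $tX$.

By induction, $q_{(0)}$ is conjugate to $1\otimes d_0$ by an automorphism of $C$ which is the identity modulo $\m$. Hence $W(\phi)\simeq Z\otimes H(\FF(R_0))=Z$. \qed

\begin{lemma}\label{lem:first}
Over $\CC[\ep]/(\ep^2)$, suppose that $W(\ep\phi)$ or $\WW(\ep\phi)$ has generators lifting the $w_a$, with bracket $K+\ep\pi_1$, where $\pi_1$ is linear. Then $\pi_1$ induces $\phi^\sharp$ on wedge modes.
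\end{lemma}
\begin{proof}
By Proposition \ref{prop:decomp}, $V(\ep\phi)$ has two systems of generators which agree modulo $\ep$. One has bracket $K+\ep\,\iota\phi$. The other has bracket $K+\ep\pi_1$, with $\pi_1$ extended by zero on $R_E$. So these two cocycles are cohomologous. Restrict and project to $R_W$, and apply Corollary \ref{cor:exact}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quantum}}\label{app:quantum}

\subsubsection{Proof of (1)}
Let $V$ be a deformation of $\FF_\g$. Then $X=V\otimes\BB$ is a deformation of $\FF(R(\g))$. We construct, by induction on $n$, a Lie structure $\phi$ over $A/I_n$ and homogeneous lifts $u_a\in X/I_nX$ of the elements $a\in\g$ which satisfy \eqref{eq:affine}. For $n=1$, take $\phi=0$.

For the inductive step, lift the $u_a$ linearly in $a$, and lift $\phi$ to any invariant skewsymmetric form. Modulo $I_{n+1}$,
\begin{equation}\label{eq:step}
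[u_a{}_\lambda u_b]=K(a,b;\lambda)+u_{[a,b]}+tQ(a,b;\lambda)
\end{equation}
for a cochain $Q\in C^2(R(\g))$ of shift zero. The lifted bracket is not yet known to satisfy the Jacobi identity. However,
\[
\big([a,[b,c]]-[b,[a,c]]-[[a,b],c]\,\big|\,d\big)=-([a,b]|[c,d])+([a,c]|[b,d])-([a,d]|[b,c])
\]
is skewsymmetric and invariant, and it vanishes modulo $I_n$. So it equals $t\psi(a,b,c,d)$ for some $\psi\in\Alt^4_0(\g)$.

Insert \eqref{eq:step} into the Jacobi identity of $X$. The terms involving $K$ are
\[
K(a,[b,c];\lambda)-K(b,[a,c];\mu)-K([a,b],c;\lambda+\mu)=\phi(Fa,b,c)+\phi(a,Fb,c)+\phi(a,b,Fc)=0.
\]
Terms such as $tQ(a,[b,c];\lambda)$ vanish, because $\phi\equiv0$ modulo $\m$. What remains is
\[
\iota\psi+\delta Q=0.
\]
Lemma \ref{lem:key} (2) with $p=3$ gives $\psi=0$. Thus the lift of $\phi$ is a Lie structure, and $Q$ is a cocycle. The same lemma with $p=2$ gives $Q=\iota\chi+\delta y$ with $\chi\in\Alt^3_0(\g)$. Replace $\phi$ by $\phi+t\chi$ and $u_a$ by $u_a-ty(a)$. Since $t\m=0$, this preserves the Jacobi identity of $\phi$ and removes $Q$ from \eqref{eq:step}. The induction is complete.

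In the limit we obtain a Lie structure $\phi$ over $A$. Over each $A/I_n$, the $u_a$ define a homomorphism $V(\phi)\to V\otimes\BB$. It is the identity modulo $\m$, hence an isomorphism. By Proposition \ref{prop:decomp} (2), $W(\phi)\simeq V$ over $A/I_n$. These isomorphisms are compatible, because the correction in each step vanishes modulo the preceding ideal. The weight spaces of $V$ and $W(\phi)$ are free of finite rank, and hence complete. So $W(\phi)\simeq V$ over $A$.

\subsubsection{Proof of (2)}
Conjugate Lie structures have isomorphic reductions. Conversely, let $W(\phi)\simeq W(\phi')$. By Proposition \ref{prop:decomp}, there are compatible isomorphisms of deformations $\Theta:V(\phi)\to V(\phi')$ over the rings $A/I_n$.

Suppose that $\phi\equiv\phi'$ and $\Theta(a)\equiv a$ modulo $I_n$ for all $a\in\g$. Modulo $I_{n+1}$, write $\phi-\phi'=t\psi$ and $\Theta(a)=a+ty(a)$. Since $\Theta$ preserves \eqref{eq:affine}, we have $\iota\psi=\delta y$. By Lemma \ref{lem:key} (2), $\psi=0$ and $y(a)=\chi^\sharp(a)+Y_{(0)}a$, where $\chi\in\Alt_0^2(\g)$ and $Y$ has weight $1$. The operator $g_n=\exp(-t\chi^\sharp)$ is an $\sll_2$-equivariant isometry. Lift $Y$ to $V(\phi')$. Compose $\Theta$ with $\exp(-tY_{(0)})$ and then with the isomorphism $V(\phi')\to V(g_n\phi')$, and replace $\phi'$ by $g_n\phi'$. The two congruences now hold modulo $I_{n+1}$. The product of the $g_n$ converges and conjugates the original $\phi'$ to $\phi$. \qed

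\subsection{Proof of Theorem \ref{thm:classical}}\label{app:classical}

\subsubsection{Proof of (1)}
By Lemma \ref{lem:linear}, a nondegenerate PVA with $P_{1/2}=0$ is the differential algebra $S(R_W)$ with a bracket $\pi=\sum_{r\geq0}\pi_r$. Here $\pi_0=K$, and $\pi_r\in C^2(R_W)$ has shift zero and polynomial degree $r$. For the Schouten bracket on cochains \cite{DSK13}, we may take $\delta=[\pi_0,\cdot\,]$. The Jacobi identity then reads
\begin{equation}\label{eq:MC}
2\,\delta\pi_r+\sum_{i=1}^{r-1}[\pi_i,\pi_{r-i}]=0,\qquad r\geq1.
\end{equation}
In particular, $\pi_1$ is a cocycle. By Corollary \ref{cor:exact}, the Lie bracket of $\g(P)$ is $\phi^\sharp$ for some $\phi\in\Alt_0^3(\g)$. So $\phi$ is a Lie structure.

For injectivity, let $\pi$ and $\pi'$ give the same $\phi$, and suppose that they agree in degrees less than $r$, where $r\geq1$. By \eqref{eq:MC}, $\pi_r'-\pi_r$ is a cocycle. If $r=1$, it vanishes on wedge modes. So in all cases Corollary \ref{cor:exact} gives $\pi_r'-\pi_r=\delta y$, with $y$ of degree $r+1$. The change of generators $u\mapsto u+y(u)$ makes $\pi$ agree with $\pi'$ in degree $r$ as well. It does not affect generators of weight less than $r+1$. Hence the composite of these changes is well defined, and it is an isomorphism.

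For surjectivity, let $\phi$ be a Lie structure and put $\pi_1=\iota_W\phi$. Suppose that \eqref{eq:MC} has been solved for all indices less than $r$, where $r\geq2$. By the Jacobi identity of the Schouten bracket, the sum in \eqref{eq:MC} is a cocycle, of polynomial degree $r-1$. For $r>2$ it is exact by Corollary \ref{cor:exact}. For $r=2$ it induces on wedge modes a multiple of the Jacobiator of $\phi^\sharp$, which is zero, so it is again exact. Thus $\pi_r$ exists. For a given pair of generators only finitely many $\pi_r$ are nonzero, by weight. So $\pi$ is a PVA structure whose wedge algebra is given by $\phi$.

\subsubsection{Proof of (2)}
If $P$ is of strong CFT type, then $L_{(0)},L_{(1)},L_{(2)}$ define a homomorphism $\sll_2\to\g(P)$. By Lemma \ref{lem:linear} (3), $\ad L_{(0)}=F$ and $\ad L_{(1)}=-H$. These two operators determine the third, so $\phi$ is inner.

For the converse, we first claim that an even PVA derivation $D$ of integer weight $s\geq0$ which acts trivially on $\g(P)$ equals $Y_{(0)}$ for some $Y\in P_+^2$ of weight $s+1$. Indeed, its component of lowest polynomial degree $r\geq1$ is a cocycle. By Corollary \ref{cor:exact} it equals $\delta Y'$, with $Y'$ of degree $r+1$. The derivation $D-Y'_{(0)}$ again acts trivially on $\g(P)$, and it starts in a higher degree. In weight $s+1$ the polynomial degree is bounded, so the procedure ends. This proves the claim.

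Let $\phi$ be inner. By Lemma \ref{lem:linear} (3), the modes $(w_F)_{(0)}$ and $(w_F)_{(1)}$ are the elements $F$ and $-H$ of $\g(P)$. The claim applied to $\partial-(w_F)_{(0)}$ gives $L\in w_F+P_+^2$ with $L_{(0)}=\partial$. Then the difference between $L_{(1)}$ and the weight operator is a PVA derivation of weight zero, acting trivially on $\g(P)$. It vanishes by the claim, since $P_+^2$ has no elements of weight $1$. As $(w_F)_{(2)}$ is a wedge mode, $L_{(2)}P_1=0$. Finally, skewsymmetry gives $L_{(2)}L=0$. So $L$ is a conformal vector of the required kind.

If $L'$ is another one, then $Y=L-L'$ satisfies $Y_{(1)}=0$. Skewsymmetry gives $0=Y_{(1)}L=2Y-\partial L_{(2)}Y$, so $Y=\partial J$ with $J\in P_1$. Now $Y_{(2)}=-2J_{(1)}$ vanishes on $P_1$, and nondegeneracy gives $J=0$.

\subsubsection{Proof of (3)}
The first assertion follows from Lemma \ref{lem:linear}. Let $\dim\g<\infty$, and consider $\WW(\ep\phi)$ over $\CC[\ep]$. Grade its BRST complex by polynomial degree, with $\ep$ of degree $-1$. The $\lambda$-bracket has degree $-2$ and the differential has degree $0$. So the generators in Proposition \ref{prop:KW} can be chosen of degree $1$. After a linear change, they reduce to the $w_a$ modulo $\ep$. Their bracket is then $K+\sum_{r\geq1}\ep^r\pi_r$, with $\pi_r$ of polynomial degree $r$. By Lemma \ref{lem:first}, $\pi_1$ induces $\phi^\sharp$ on wedge modes. Setting $\ep=1$, we see that $\WW(\phi)$ is nondegenerate with Lie structure $\phi$. By (1), it is isomorphic to $P$. \qed

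\end{document}
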